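\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gS}{\mathbf{S}}
\newcommand{\Ch}{\mathbf{Ch}}
\newcommand{\Com}{\mathbf{Com}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lra}{\longrightarrow}

\title{Chow varieties as commutative monoids}
\author{Claude}
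\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Addition of cycles makes the Chow varieties of $p$-cycles in $\bP^n$ into a graded commutative monoid. We give a derived presentation of this monoid, whose generators are the 1-point compactifications of the spaces of irreducible subvarieties, and answer Lawson's question of whether the homotopy groups of Chow varieties stabilise with the degree. Using the presentation we show that those of dimension at most 8 do. In general they do not: if $2 \leq p \leq n-2$, or if $p=1$ and $n \geq 15$, then their total rank in a fixed range of dimensions tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

Fix $0 \leq p<n$, and let $\cC_d=\cC_{p,d}(\bP^n)$ be the Chow variety of effective $p$-dimensional cycles of degree $d$ in complex projective space, with its analytic topology. Adding a fixed $p$-plane $L$ embeds $\cC_d$ in $\cC_{d+1}$, and Lawson \cite{Lawson} identified the union of these spaces as
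\begin{equation}\label{eq:Lawson}
\cC_\infty \simeq K(\bZ,2) \times K(\bZ,4) \times \cdots \times K(\bZ,2(n-p)).
\end{equation}
He also proved that each $\cC_d$ is simply connected and that $\pi_i(\cC_d) \to \pi_i(\cC_\infty)$ is onto for $i \leq 2d$, and asked whether it is an isomorphism in this range. This is so for $p=0$, when $\cC_d$ is a symmetric power, and for $p=n-1$, when it is a projective space. We shall answer the question, treating low degrees by regarding all the $\cC_d$ as a single algebraic object.

We work in the symmetric monoidal category $\mathsf{Top}_*^\bN$ of $\bN$-graded pointed spaces. The notation $A[e]$ means the pointed space $A$ placed in grading $e$, and $\Com(-)$ is the free unital commutative monoid. Under addition of cycles
$$\Ch : d \longmapsto (\cC_d)_+$$
is a unital commutative monoid. It is exhausted by the closed submonoids $\Ch_{\leq e}$ of cycles whose components all have degree at most $e$, starting from $\Ch_{\leq 0}=S^0[0]$. Let $I_e \subset \cC_e$ be the open set of reduced irreducible cycles and $D_e$ be its complement, so that $\cC_e/D_e$ is the 1-point compactification $I_e^+$.

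\begin{thm}\label{thm:Presentation}
For each $e \geq 1$ the square
\begin{equation*}
\begin{tikzcd}
\Com((D_e)_+[e]) \rar \dar & \Ch_{\leq e-1} \dar \\
\Com((\cC_e)_+[e]) \rar & \Ch_{\leq e}
\end{tikzcd}
\end{equation*}
is both a pushout and a homotopy pushout of unital commutative monoids: it induces an equivalence
$$\Com((\cC_e)_+[e]) \otimes^\bL_{\Com((D_e)_+[e])} \Ch_{\leq e-1} \overset{\sim}\lra \Ch_{\leq e}.$$
\end{thm}

Thus $\Ch$ is assembled by freely attaching the spaces $I_e^+$. We will deduce that the first obstruction to homological stability for the $\cC_d$ is exactly a homology group of $I_d^+$ (Proposition \ref{prop:Criterion}). Showing that these groups vanish in low degrees gives a partial positive answer.

\begin{thm}\label{thm:Low}
For all $p$ and $n$, the map $\cC_d \to \cC_\infty$ is an isomorphism on rational homotopy and homology groups in degrees $i \leq \min(2d,8)$. For all large $d$ it is an isomorphism on integral homotopy groups in degrees $i \leq 8$.
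\end{thm}

Our main result is that they do not vanish in general, and that products of the resulting classes destroy stability completely.

\begin{thm}\label{thm:Main}
Suppose that $2 \leq p \leq n-2$, or that $p=1$ and $n \geq 15$. Then for every $a>0$ there is a $k$ such that
$$\sum_{i \leq k} \dim H_i(\cC_d;\bQ) \geq d^a \quad \text{for all large } d.$$
For such a $k$ we have $\sum_{i \leq k} \operatorname{rank} \pi_i(\cC_d) \to \infty$ as $d \to \infty$.
\end{thm}

In view of \eqref{eq:Lawson}, the answer to Lawson's question is therefore no. It remains no after tensoring with $\bQ$, and after replacing $2d$ by any function of $d$ which tends to infinity. Together with the two classical cases this decides whether stability holds for every pair $(p,n)$, except for curves in $\bP^n$ with $3 \leq n \leq 14$. I have not been able to treat these twelve cases, nor to find the least degree in which stability fails.

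The geometric input to Theorem \ref{thm:Main} is that a fixed projective space contains subvarieties of arbitrarily large degree which move in families of bounded dimension (Theorem \ref{thm:Small}). For example there are such surfaces in $\bP^4$, and such smooth curves in $\bP^{15}$.

\vspace{2ex}

\noindent \textbf{Context.} The point of view of Theorems \ref{thm:Presentation} and \ref{thm:Low} is taken from Randal-Williams \cite{RW}, who presents the monoid of compactified configuration spaces as a derived tensor product of free commutative monoids, and the proof of Theorem \ref{thm:Presentation} is modelled on his flatness argument. That homological stability is governed by the generators of such a presentation is a principle of Kupers--Miller \cite{KM} and Galatius--Kupers--Randal-Williams \cite{GKRW}. For hypersurfaces, Chen \cite{Chen} has studied the cohomology of $I_d$ by stratifying according to factorisation type. The surfaces used below are Hirzebruch's \cite{Hirzebruch}, and we depend on the theorem of Bauer--Catanese \cite{BC} that they are rigid. Abelian covers have been used to control deformations in many other places, notably by Vakil \cite{Vakil}.

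A survey of the topology of Chow varieties, with calculations in the lowest degrees, can be found in \cite{Hu}. Lawson's method, which deforms a high multiple of a given family of cycles, has recently been applied to the Lawson homology of the $\cC_d$ by Chen--Hu \cite{ChenHu}. Theorem \ref{thm:Main} shows that no method can identify the homology of $\cC_d$ with that of $\cC_\infty$ in a growing range, even rationally. For the range $2d$, Example \ref{ex:Veronese} gives a short check of this.

\section{Applications}\label{sec:Applications}

\subsection{Homological stability and irreducible cycles}

Let $J_1$ be the Grassmannian $\cC_1$ based at $L$, and let $J_e=I_e^+$ for $e \geq 2$. These spaces are connected, as $\cC_e$ is connected and $D_e \neq \emptyset$ for $e \geq 2$. Write $\SP^r(A)=[A^{\wedge r}]_{\mathfrak{S}_r}$. For $d \geq 2$ there is a cofibre sequence
\begin{equation}\label{eq:Cofibre}
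D_d/\cC_{d-1} \lra \cC_d/\cC_{d-1} \lra I_d^+.
\end{equation}
The presentation gives its first term a finite filtration (Lemma \ref{lem:Graded}), whose quotients are the spaces
\begin{equation}\label{eq:Graded}
\bigwedge_{e} \SP^{r_e}(J_e) \qquad \text{with } \sum_e e\, r_e=d \text{ and } \sum_e r_e \geq 2.
\end{equation}

\begin{prop}\label{prop:Criterion}
Let $k \geq 0$. The groups $H_i(\cC_d,\cC_{d-1};\bZ)$ vanish for $i \leq k$ and all large $d$ if and only if the groups $\widetilde{H}_i(I_d^+;\bZ)$ do. In this case
$$H_{k+1}(\cC_d,\cC_{d-1};\bZ) \cong \widetilde{H}_{k+1}(I_d^+;\bZ) \quad \text{for all large } d.$$
\end{prop}

\begin{proof}
Both conditions hold for $k=0$. By induction on $k$ it is enough to assume the second condition and deduce that \eqref{eq:Cofibre} gives $H_i(\cC_d,\cC_{d-1}) \cong \widetilde{H}_i(I_d^+)$ for $i \leq k+1$ and large $d$.

Say that a pointed space \emph{starts in degree} $a$ if its reduced homology vanishes in degrees less than $a$. By Dold--Puppe \cite[Satz 12.1]{DP}, if $A$ starts in degree $a \geq 1$ and $r \geq 1$ then $\SP^r(A)$ starts in degree $a+r-1$. By assumption there is an $e_0$ such that $J_e$ starts in degree $a_e$, where $a_e=k+1$ for $e \geq e_0$ and $a_e=1$ otherwise. So \eqref{eq:Graded} starts in degree $\sum_{r_e>0}(a_e+r_e-1)$. If $r_e>0$ for some $e \geq e_0$ then this is at least $k+2$, since $\sum r_e \geq 2$. If not then it is $\sum r_e \geq d/e_0$. Hence $D_d/\cC_{d-1}$ starts in degree $k+2$ for large $d$, as required.
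\end{proof}

With rational coefficients one can keep track of the range.

\begin{prop}\label{prop:Rational}
Let $c \in \bN \cup \{\infty\}$. Then $H_i(\cC_d,\cC_{d-1};\bQ)=0$ for all $d \geq 1$ and $i<\min(2d,c)$ if and only if $\widetilde{H}_i(I_d^+;\bQ)=0$ for all $d \geq 2$ and $i<\min(2d,c)$.
\end{prop}

\begin{proof}
The space $J_1=\cC_1/\cC_0$ starts in degree 2. Suppose that $J_e$ starts rationally in degree $\min(2e,c)$ for each $e<d$. The reduced rational homology of $\SP^r(A)$ is the $r$th graded symmetric power of that of $A$, and $e \mapsto \min(2e,c)$ is subadditive. So each space \eqref{eq:Graded} starts rationally in degree $\min(2d,c)$, and the second map in \eqref{eq:Cofibre} is a rational homology isomorphism below this degree. Both implications follow by induction on $d$.
\end{proof}

\subsection{Stability in low degrees}

We will use these criteria backwards for hypersurfaces, and then forwards in general. It is convenient to pass to compactly-supported cohomology with field coefficients. The property that $H^i_c$ vanishes for all $i<c$ is inherited by a space from the strata of a finite stratification, and by the source of a map from its fibres (by the Leray spectral sequence).

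\begin{lem}\label{lem:Orbits}
Let $I'_d \subset I_d$ consist of the subvarieties which have codimension at least two in their linear span. Then $H^i_c(I'_d)=0$ for $i<10$, with coefficients in any field.
\end{lem}

\begin{proof}
Stratify $I'_d$ by the dimensions of the span and of the vertex. Each stratum maps to a flag manifold. A fibre of this map is the space $Z$ of irreducible subvarieties $X \subset \bP^s$, of a fixed degree and a fixed positive dimension, which have codimension at least two, span $\bP^s$, and are not cones. In particular $s \geq 3$.

The group $U$ of unitriangular matrices acts on $Z$, and its orbits are affine spaces. By Rosenlicht's theorem \cite{Rosenlicht}, $Z$ has a finite invariant stratification whose strata admit geometric quotients. So it suffices to show that all orbits have dimension at least 5. If $s=3$ then $\dim U=6$ and $X$ is a curve. The stabiliser of $X$ is unipotent and acts faithfully on $X$, so has dimension at most 1.

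Let $s \geq 4$, and put $V=\langle x_1,\ldots,x_s \rangle$ and $V'=\langle x_2,\ldots,x_s \rangle$. The Lie algebra of $U$ contains the $(2s-1)$-dimensional space of vector fields
$$\xi=\ell_0 \partial_0+\ell_1 \partial_1, \qquad \ell_0 \in V,\ \ell_1 \in V'.$$
Let $\mathfrak{s}$ consist of those which are tangent to the affine cone $\hat{X}$. We claim that $\dim \mathfrak{s} \leq s-2$, so that the orbit has dimension at least $s+1 \geq 5$.

No nonzero constant vector field is tangent to $\hat{X}$, and no nonzero linear form vanishes on it. Hence $\xi \mapsto \ell_1$ is injective on $\mathfrak{s}$. For $\xi,\xi' \in \mathfrak{s}$ the field $\ell_1'\xi-\ell_1\xi'$ is a multiple of $\partial_0$, so vanishes on $\hat{X}$. Thus the rational function $f=\ell_0/\ell_1$ on $\hat{X}$ is the same for all nonzero $\xi \in \mathfrak{s}$, and it is not constant because $f\partial_0+\partial_1$ is tangent to $\hat{X}$.

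If $\dim \mathfrak{s}=s-1$ then $fV' \subset V$. We cannot have $fV' \subset V'$, as $f$ is not constant, so $x_1 \in fV'+V'$. As $\dim V' \geq 2$ there is also a nonzero $\ell \in V'$ with $f\ell \in V'$. It follows that $f$, and then $x_1$, is a rational function of $x_2,\ldots,x_s$ on $\hat{X}$. Such functions are annihilated by each $\xi \in \mathfrak{s}$, whereas $\xi(x_1)=\ell_1$. This contradiction proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Low}]
First let $n=p+1$. Then $\cC_{d-1} \subset \cC_d$ is a linear inclusion of projective spaces and $\dim \cC_{d-1} \geq d-1$, so $H_i(\cC_d,\cC_{d-1};\bZ)=0$ for $i<2d$. By Propositions \ref{prop:Criterion} and \ref{prop:Rational}, for $d \geq 2$ we have
\begin{equation}\label{eq:Vanishing}
\begin{aligned}
\widetilde{H}_i(I_d^+;\bQ)&=0 \quad \text{for } i<\min(2d,10),\\
\widetilde{H}_i(I_d^+;\bZ)&=0 \quad \text{for } i<10 \text{ and } d \text{ large}.
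\end{aligned}
\end{equation}
For general $n$ and $d \geq 2$, taking the span maps $I_d \setminus I_d'$ to a Grassmannian, and the fibres are the spaces just considered. With Lemma \ref{lem:Orbits} this proves \eqref{eq:Vanishing} for all $n$. The same two propositions now give the corresponding vanishing of $H_i(\cC_d,\cC_{d-1})$. The statements about homotopy groups follow from the Whitehead theorem and its rational form, as the $\cC_d$ are simply connected.
\end{proof}

\subsection{Failure of stability}

Let $W$ be an irreducible component of $\cC_d$. Its fundamental class $[W] \in H_{2\dim W}(\cC_d)$ is detected by local homology at a general point of $W$. It follows that the classes of distinct components are linearly independent. Call $W$ \emph{primitive} if it meets $I_d$; then $[W]$ has nonzero image in $\widetilde{H}_*(I_d^+)$. By Proposition \ref{prop:Criterion} the following result, proved in Section \ref{sec:Small}, is therefore incompatible with homological stability.

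\begin{thm}\label{thm:Small}
Suppose that $2 \leq p \leq n-2$, or that $p=1$ and $n \geq 15$. Then there are positive integers $b$, $c$ and $N$ such that for each $m \geq 4$ the Chow variety of degree $cm^b$ has a primitive component $W_m$ of dimension at most $N$.
\end{thm}

To obtain the growth in Theorem \ref{thm:Main} we multiply these classes. The next lemma says that the classes of primitive components generate a polynomial subring of the rational homology of $\Ch$.

\begin{lem}\label{lem:Sums}
Let $1 \leq p \leq n-2$, and let $W^1,\ldots,W^s$ be primitive components of any degrees, not necessarily distinct. Then $W^1+\cdots+W^s$ is an irreducible component of dimension $\sum \dim W^j$, and it determines the $W^j$ up to order.
\end{lem}

\begin{proof}
Addition is a finite morphism, so $W=\sum W^j$ is closed and irreducible of this dimension. A general point of $W$ is a sum of general points of the $W^j$, which gives the last claim. It remains to show that $W$ has an interior point.

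Choose irreducible cycles $X_j \in W^j$, each lying on no other component. The connected group $\mathrm{PGL}_{n+1}(\bC)$ preserves each component, so after general translations we may assume that the $X_j$ meet pairwise in dimension at most $2p-n \leq p-2$. A general linear subspace $\Pi$ of codimension $p-1$ then meets them in disjoint curves. Choose disjoint open neighbourhoods $U_j \subset \Pi$ of these curves.

Suppose that irreducible cycles $Z_\nu$ converge to a sum $Z$ of some of the $X_j$. For large $\nu$ the set $Z_\nu \cap \Pi$ lies in $\bigcup U_j$. It meets $U_j$ whenever $X_j$ occurs in $Z$, since $\Pi$ meets $X_j$ transversely at some smooth point of $Z$. But an irreducible projective variety meets any linear subspace of codimension less than its dimension in a connected set \cite[Theorem 2.1]{FL}. So $Z$ is a single $X_j$.

Now take any sequence of cycles converging to $X=\sum X_j$. After passing to a subsequence they all have the same number of components, counted with multiplicity, and each of these converges. The limits add up to $X$, so by the above they are the $X_j$. The subsequence therefore eventually lies in $W$. Hence $W$ is a neighbourhood of $X$.
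\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We use the primitive components $W_m$ for $m \geq 4$, and the primitive component $\cC_1$ of degree 1. Enlarge $N$ so that $\dim \cC_1 \leq N$. By Hilbert's solution of Waring's problem \cite{Hilbert}, every natural number is a sum of boundedly many $b$th powers. It follows that there is a $g$ such that every natural number is the total degree of a list of at most $g$ of our components: the remainder modulo $c$, and the terms $cm^b$ with $m \leq 3$, are made up with copies of $\cC_1$.

Fix $s>ab$. Choose any $s$ distinct integers $m$ with $4 \leq m \leq (d/cs)^{1/b}$, and complete the corresponding $W_m$ to a list of at most $s+g$ components of total degree $d$. For large $d$ the number of choices is at least a positive constant times $d^{s/b}$, and each unordered list arises from at most $\binom{s+g}{s}$ of them. So by Lemma \ref{lem:Sums}, for large $d$ the variety $\cC_d$ has at least $d^a$ components of dimension at most $(s+g)N$. Their fundamental classes prove the first statement, with $k=2(s+g)N$.

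The minimal Sullivan model of $\cC_d$ has $\operatorname{rank}\pi_i(\cC_d)$ generators of degree $i$. If $\rho$ is the number of generators of degree at most $k$, then $\sum_{i \leq k}\dim H_i(\cC_d;\bQ) \leq (1+\rho)^k$. This proves the second statement.
\end{proof}

\begin{example}\label{ex:Veronese}
The particular range $2d$ can be ruled out using only Lemma \ref{lem:Dimension} below. The quadratic Veronese embedding $\bP^{14} \subset \bP^{119}$ has degree $d=2^{14}=16384$, and its normal bundle has $120^2-15^2=14175$ independent sections. It thus lies on a primitive component $W$ of dimension at most $14175$. The class $[W]$ is nonzero in $\widetilde{H}_*(I_d^+;\bQ)$, so does not come from $\cC_{d-1}$, although its degree is less than $2(d-1)$.
\end{example}

\section{Proof of Theorem \ref{thm:Presentation}}

Fix $e$, and abbreviate $\gS=\Com((D_e)_+[e])$ and $\gR=\Com((\cC_e)_+[e])$. Let $F_r\gR$ be the $\gS$-submodule of those unordered tuples which have at most $r$ entries in $I_e$. It is closed, because $I_e$ is open, and $F_0\gR=\gS$. In each grading this filtration is finite. Let $Q_r \subset \Sym^r(\cC_e)$ be the subvariety of tuples having an entry in $D_e$. Pairs of projective varieties can be triangulated, so this inclusion is a closed cofibration.

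\begin{lem}\label{lem:Pushout}
For any $\gS$-module $\gM$ and any $r \geq 1$ there is a pushout square
\begin{equation*}
\begin{tikzcd}
(Q_r)_+[er] \otimes \gM \rar \dar & F_{r-1}\gR \otimes_\gS \gM \dar \\
\Sym^r(\cC_e)_+[er] \otimes \gM \rar & F_r\gR \otimes_\gS \gM.
\end{tikzcd}
\end{equation*}
\end{lem}

\begin{proof}
As $- \otimes_\gS \gM$ preserves pushouts, we may take $\gM=\gS$. A tuple in $F_r\gR \setminus F_{r-1}\gR$ splits uniquely into $r$ entries in $I_e$ and a tuple in $D_e$. So in each grading the map from the pushout to $F_r\gR$ is a continuous bijection from a compact space to a Hausdorff space.
\end{proof}

\begin{lem}\label{lem:Flat}
If $\gM \to \gM'$ is a weak equivalence of $\gS$-modules which are well-based in each grading, then $\gR \otimes_\gS \gM \to \gR \otimes_\gS \gM'$ is a weak equivalence.
\end{lem}

\begin{proof}
For such modules the left-hand map in Lemma \ref{lem:Pushout} is a closed cofibration, so the square is a homotopy pushout. Its two left-hand terms preserve weak equivalences of well-based objects. By induction on $r$ so does $F_r\gR \otimes_\gS -$, and in any given grading this agrees with $\gR \otimes_\gS -$ once $r$ is large.
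\end{proof}

\begin{lem}\label{lem:Strict}
Addition of cycles induces an isomorphism $\gR \otimes_\gS \Ch_{\leq e-1} \to \Ch_{\leq e}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Pushout}, a point of the source other than the basepoint is a pair, consisting of an unordered tuple in $I_e$ and a cycle whose components have degree less than $e$. Cycles decompose uniquely into irreducible ones, so the map is a bijection. In each grading its source is compact and its target is Hausdorff.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Presentation}]
Pushouts of commutative monoids are relative tensor products, so the square is a pushout by Lemma \ref{lem:Strict}. The derived tensor product is the bar construction
$$B(\gR,\gS,\Ch_{\leq e-1})=\gR \otimes_\gS B(\gS,\gS,\Ch_{\leq e-1}).$$
The augmentation $B(\gS,\gS,\Ch_{\leq e-1}) \to \Ch_{\leq e-1}$ is a weak equivalence of well-based modules, and Lemma \ref{lem:Flat} finishes the proof.
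\end{proof}

Finally we extract the filtration used in Section \ref{sec:Applications}.

\begin{lem}\label{lem:Graded}
For $d \geq 2$ the space $D_d/\cC_{d-1}$ has a finite filtration by cofibrations whose quotients are the spaces \eqref{eq:Graded}.
\end{lem}

\begin{proof}
Let $\Ch_{\leq e}/L$ be the quotient of $\Ch_{\leq e}$ by the cycles containing $L$. Then $\Ch_{\leq 1}/L=\Com(J_1[1])$, and for $e \geq 2$ Lemma \ref{lem:Strict} gives $\Ch_{\leq e}/L=\gR \otimes_\gS (\Ch_{\leq e-1}/L)$. By Lemma \ref{lem:Pushout} this is filtered with quotients
$$\SP^r(J_e)[er] \otimes (\Ch_{\leq e-1}/L), \qquad r \geq 0.$$
Iterate this, and note that $D_d/\cC_{d-1}=(\Ch_{\leq d-1}/L)(d)$.
\end{proof}

\section{Proof of Theorem \ref{thm:Small}}\label{sec:Small}

\subsection{Deformations of cycles}

Any component of $\cC_d$ passing through a point of $I_d$ is primitive. So we must find irreducible subvarieties of degree $cm^b$ at which the Chow variety has bounded dimension. Some of ours will be singular, and we use the following estimate.

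\begin{lem}\label{lem:Dimension}
Let $X \subset \bP^n$ be irreducible of dimension $p \leq n-2$ and degree $d$, and let $h$ be the dimension of the space of holomorphic sections of the normal bundle $\nu$ of its smooth locus $X^\circ$. Then $\cC_d$ has dimension at most $h$ at $X$.
\end{lem}

\begin{proof}
We may assume that $h$ is finite. For $x \in X^\circ$, a general $(n-p-1)$-plane $\Pi$ through $x$ meets $X$ only at $x$, and $T_x\Pi$ maps isomorphically to a general hyperplane of $\nu_x$. We can therefore choose $h$ such pairs $(x_j,\Pi_j)$ so that no nonzero section $\sigma$ of $\nu$ has $\sigma(x_j) \in T_{x_j}\Pi_j$ for all $j$.

The cycles which meet $\Pi_j$ form a hyperplane section of $\cC_d$ in Chow coordinates. So if the lemma is false then there is a nonconstant holomorphic arc $t \mapsto X_t$ with $X_0=X$, such that each $X_t$ meets each $\Pi_j$.

Near a point of $X^\circ$ choose coordinates $(z,w)$ in which $X=\{w=0\}$. As $X$ has multiplicity one, for small $t$ the cycle $X_t$ is there a graph $w=f(z,t)$, with $f$ holomorphic and $f(z,0)=0$. The power of $t$ dividing $f$ does not depend on the chart, by the identity theorem and the connectedness of $X^\circ$. It is finite, as otherwise $X_t$ would contain $X$ and so equal it. The leading coefficients of $f$ therefore define a nonzero section $\sigma$ of $\nu$.

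At $x_j$ we may choose the coordinates so that $\Pi_j=\{z=0,\ w_1=0\}$. For small $t$ the cycle $X_t$ can meet $\Pi_j$ only near $x_j$, so $f_1(0,t)=0$. Thus $\sigma(x_j) \in T_{x_j}\Pi_j$ for every $j$, a contradiction.
\end{proof}

\subsection{Dimension at least two}

Let $Y$ be the del Pezzo surface of degree 5, with its ten lines $E_j$. Their sum $E \sim -2K_Y$ is ample, and $E^2=20$. The lattice
$$\Lambda=\Big\{a \in \bZ^{10} : \sum a_jE_j \sim 0\Big\}$$
has rank 5. Choose rational functions $f_a$ with divisor $\sum a_jE_j$, multiplicatively in $a \in \Lambda$. Let $\pi : S_m \to Y$ be the normalisation of $Y$ in the field generated by $m$th roots $u_a$ of the $f_a$, again chosen multiplicatively. This is the Hirzebruch--Kummer covering of exponent $m$ of the complete quadrangle. We need the following known facts.
\begin{enumerate}
\item The surface $S_m$ is smooth, $\pi$ is Galois with group $(\bZ/m)^5$, and $\pi^*E_j=mR_j$ with $R_j$ reduced \cite{Hirzebruch}.
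\item For $m \geq 4$ we have $H^1(S_m,T_{S_m})=0$. This is the main theorem of \cite{BC}.
\item The Cox ring of $Y$ is generated by the equations of the lines \cite{BP}. That is, $H^0(Y,\cO(\sum c_jE_j))$ is spanned by those $f_a$ with $a_j \geq -c_j$ for all $j$.
\end{enumerate}
Put $R=\sum R_j$. Then $mR=\pi^*E$, so $R$ is ample and $R^2=20m^3$. The canonical class $\pi^*K_Y+(m-1)R$ is numerically $(\tfrac{m}{2}-1)R$, so for $m \geq 4$ it is ample and $H^0(S_m,T_{S_m})=0$.

\begin{lem}\label{lem:Kummer}
There is an $\ell$, independent of $m$, such that $\ell R$ is very ample. Moreover $h^0(S_m,\cO(2\ell R))$ is bounded independently of $m$.
\end{lem}

\begin{proof}
For $r \geq 0$ let $P_r=\{a \in \Lambda : a_j \geq -r \text{ for all } j\}$. This set is finite, because intersecting with $K_Y$ shows that $\sum a_j=0$ on $\Lambda$. We claim that $H^0(S_m,\cO(rR))$ is spanned by the $u_a$ with $a \in P_r$.

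It is spanned by eigenvectors for the Galois group, which have the form $fu_a$ with $f \in \bC(Y)$. Such a function is a section of $\cO(rR)$ precisely when $f$ is a section of $\cO(\sum \lfloor (a_j+r)/m \rfloor E_j)$. By (3) we may then take $f=f_{a'}$ with $a'_j \geq -\lfloor (a_j+r)/m \rfloor$. In this case $fu_a=u_{a+ma'}$ and $a+ma' \in P_r$, which proves the claim.

So for every $m$ the section ring of $R$ is a quotient of the same graded monoid ring $\bigoplus_r \bC\{P_r\}$, which is finitely generated by Gordan's lemma. Choose $\ell$ such that its $\ell$th Veronese subring is generated in degree one. Then $\ell R$ is ample with section ring generated in degree one, so is very ample. Finally $h^0(S_m,\cO(2\ell R)) \leq |P_{2\ell}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Small} for $2 \leq p \leq n-2$]
Fix a product $B$ of $p-2$ curves of genus 2, with a very ample line bundle $H_B$. Let $\widetilde{X}=S_m \times B$ and $H=\cO(\ell R) \boxtimes H_B$. Then $H$ is very ample, $H^p=cm^3$ for a constant $c$, and $h^0(H^{\otimes 2})$ is bounded independently of $m$. Neither factor of $\widetilde{X}$ has nonzero vector fields, so by (2) and the K\"unneth formula $h^1(T_{\widetilde{X}})=h^1(T_B)$.

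Let $\phi : \widetilde{X} \to \bP^n$ be the finite morphism given by $n+1$ general sections of $H$. Identifying two given points, or killing a given tangent direction, is a condition of codimension $n$ on these sections. So the double locus of $\phi$ has codimension at least $n-p \geq 2$, and the locus $A$ where $\phi$ is not an immersion has codimension at least $n-p+1 \geq 3$. Thus $X=\phi(\widetilde{X})$ has degree $cm^3$, and off a subvariety of codimension at least two $\phi$ is an isomorphism to an open subset of $X^\circ$.

On $\widetilde{X} \setminus A$ there is an exact sequence of vector bundles
$$0 \lra T_{\widetilde{X}} \lra \phi^*T_{\bP^n} \lra \nu_\phi \lra 0.$$
Removing an analytic subset of codimension at least $i+2$ from a complex manifold does not change the $i$th cohomology of a holomorphic vector bundle \cite{Scheja}. Using this for $i=0$ and $i=1$ gives
$$h^0(X^\circ,\nu) \leq h^0(\widetilde{X} \setminus A,\nu_\phi) \leq h^0(\widetilde{X},\phi^*T_{\bP^n})+h^1(\widetilde{X},T_{\widetilde{X}}).$$
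The Koszul complex exhibits $T_{\bP^n}$ as a subbundle of a sum of $\binom{n+1}{2}$ copies of $\cO(2)$. So the right-hand side is at most $\binom{n+1}{2}h^0(H^{\otimes 2})+h^1(T_B)$, which is bounded. Now apply Lemma \ref{lem:Dimension}.
\end{proof}

\subsection{Curves}

There are no rigid curves of positive genus to play the role of $S_m$. Instead we take Kummer covers of a curve inside a toric variety, and calculate their normal bundles directly.

Let $M=\{a \in \bZ^8 : \sum a_i \text{ is even}\}$. The 256 vectors of $\Sigma=\{\pm\tfrac12\}^8$ are primitive in the dual lattice $M^\vee$, and generate it. Let $\bT$ be the smooth toric variety with characters $\chi^a$, $a \in M$, whose fan consists of the origin and the rays through the $v \in \Sigma$. It is the union of a torus and disjoint divisors $\Delta_v$.

The sixteen characters $x_i^\pm=\chi^{\pm e_i-e_1}$ define a map $\bT \to \bP^{15}$, which is an embedding on the torus. Along $\Delta_v$ exactly one homogeneous coordinate from each pair $x_i^\pm$ vanishes, it does so simply, and the signs that occur determine $v$. The ratios of the other eight generate the character lattice $v^\perp \cap M$ of $\Delta_v$. So this map is an embedding. Its image is open in the variety
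$$x_1^+x_1^-=x_2^+x_2^-=\cdots=x_8^+x_8^-,$$
and these seven equations have independent differentials along it. Hence the normal bundle of $\bT$ is $\cO(2)^{\oplus 7}$. The section $x_1^+x_1^-$ shows that $\cO(2)|_\bT=\cO(\sum \Delta_v)$.

For distinct points $t_v \in \bC$, define $\gamma : \bP^1 \to \bT$ by
$$\chi^a(\gamma(t))=\prod_{v \in \Sigma}(t-t_v)^{\langle v,a \rangle}.$$
As $\sum v=0$, it sends $\infty$ into the torus. It meets $\Delta_v$ only at $t_v$, and does so transversely.

\begin{lem}\label{lem:Balanced}
For general $t_v$ the map $\gamma$ is an embedding, and its normal bundle $\nu_\gamma$ is a sum of line bundles of degree at most $62$.
\end{lem}

\begin{proof}
The bundle $\gamma^*T_\bT$ has rank 8 and degree 256. Its sections are the $M^\vee \otimes \bC$-valued functions $w+\sum_v c_v v/(t-t_v)$. Such a section vanishes to order 33 at $\infty$ if and only if $w=0$ and
$$\sum_v c_v\, v \otimes (1,t_v,\ldots,t_v^{31})=0.$$
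We claim that for general $t_v$ these 256 vectors in $\bC^8 \otimes \bC^{32}$ are linearly independent. Their determinant is a polynomial in the $t_v$, so it is enough to find one choice of the $t_v$, not necessarily distinct, for which it is nonzero. The rows of Sylvester's $8 \times 8$ Hadamard matrix form a subgroup of $\{\pm 1\}^8$, whose cosets partition $\Sigma$ into 32 orthogonal bases. Take $t_v$ to be constant on each of these, with 32 different values. The claim then follows from the Vandermonde determinant.

So $\gamma^*T_\bT$ has no summand of degree more than 32, and must be $\cO(32)^{\oplus 8}$. A rational curve in a smooth variety of dimension at least three, along which the tangent bundle is ample, can be deformed to an embedding \cite[II.3.14]{Kollar}. Every small deformation of $\gamma$ is a torus translate of a map of the same form, so the general $\gamma$ is an embedding. Finally $\nu_\gamma$ is a quotient of $\cO(32)^{\oplus 8}$ of rank 7 and degree 254. Its summands have degree at least 32, and hence at most $254-6 \cdot 32=62$.
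\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Small} for $p=1$ and $n \geq 15$]
Fix $\gamma$ as in Lemma \ref{lem:Balanced}. The $m$th power map of the torus extends to a finite map $\bT \to \bT$ of degree $m^8$. Let $C_m \subset \bT$ be the preimage of $\gamma(\bP^1)$, with projection $\pi : C_m \to \bP^1$. As $\gamma$ is transverse to the $\Delta_v$, the power map is transverse to $\gamma$. So $C_m$ is a smooth projective curve, with normal bundle $\pi^*\nu_\gamma$ in $\bT$. It is connected, because loops around the $t_v$ represent the generators $v$ of the fundamental group $M^\vee$ of the torus.

The divisors $R_v=C_m \cap \Delta_v$ are reduced and satisfy $\pi^*(t_v)=mR_v$. With $R=\sum R_v$ we have $\cO(2)|_{C_m}=\cO(R)$, so $C_m$ has degree $128m^7$ in $\bP^{15}$. The function $\chi^a$ on $C_m$ has divisor $\sum \langle v,a \rangle R_v$, so decomposing into eigensheaves as in Lemma \ref{lem:Kummer} gives
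\begin{equation}\label{eq:Eigen}
\pi_*\cO(rR) \cong \bigoplus_{a \in M/mM} \cO_{\bP^1}(\delta_r(a)), \qquad \delta_r(a)=\sum_{v \in \Sigma}\Big\lfloor \frac{\langle v,a \rangle+r}{m} \Big\rfloor.
\end{equation}

First take $r=0$. Then $-\delta_0(a)$ is the number of pairs $\{v,-v\}$ for which $m$ does not divide $\langle v,a \rangle$. Changing the sign of $v_i$ changes $\langle v,a \rangle$ by $\pm a_i$. So if $m$ does not divide some $a_i$, then it fails to divide $\langle v,a \rangle$ for at least half of the $v$. In this case $\delta_0(a) \leq -64$, and $\nu_\gamma(\delta_0(a))$ has no sections by Lemma \ref{lem:Balanced}. At most two classes in $M/mM$ have all $a_i$ divisible by $m$. Hence
$$h^0(C_m,\pi^*\nu_\gamma) \leq 2h^0(\bP^1,\nu_\gamma).$$

Now take $r=1$, and let $\rho_v \in \{0,\ldots,m-1\}$ be the residue of $\langle v,a \rangle+1$. Then $m\,\delta_1(a)=256-\sum \rho_v$. So $\delta_1(a) \leq 256$, and $\delta_1(a)$ is negative unless $\sum \rho_v \leq 256$. The $\rho_v$ determine the class of $a$, because $\Sigma$ generates $M^\vee$. So the number of summands in \eqref{eq:Eigen} which have sections is bounded independently of $m$. It follows that $h^0(C_m,\cO(2))$ is bounded, and hence so is $h^0(C_m,\cO(1))$.

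The normal bundle of $C_m$ in $\bP^n \supset \bP^{15}$ is filtered with quotients $\pi^*\nu_\gamma$, $\cO(2)^{\oplus 7}$ and $\cO(1)^{\oplus (n-15)}$. Its space of sections therefore has bounded dimension, and Lemma \ref{lem:Dimension} applies.
\end{proof}

\begin{rem}
The proof also shows that the Hilbert scheme of smooth connected curves in $\bP^{15}$ has infinitely many components of bounded dimension. This cannot happen in $\bP^3$, where the component through a smooth curve of degree $d$ has dimension at least $\chi(\nu)=4d$. Proposition \ref{prop:Criterion} still applies there, and reduces stability to the assertion that for each $i$ the group $\widetilde{H}_i(I_d^+;\bZ)$ vanishes once $d$ is large.
\end{rem}

\end{document}
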